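\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.2in,right=1.2in,top=1in,bottom=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\KB}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\tp}{\operatorname{top}}

\begin{document}

\title{Infinitesimal control and the converse of Smith theory for
topological actions on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
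\maketitle

\begin{abstract}
Let $Y$ be the fixed set of a continuous action of the circle, or of $\Z/p$,
on a sphere. By Smith theory, $Y$ is a homology manifold with the homology of
a sphere, over $\Z$ in the first case and over $\F_p$ in the second. This
article answers questions of Quinn about the converse. For the circle the
converse holds: every compact finite-dimensional integral homology
$n$-manifold with the homology of $S^n$ is the fixed set of a semifree circle
action on $S^{n+2k}$, for each $k\geq 2$. Local simple connectivity is not
assumed. For every odd prime $p$ the converse fails: we construct an
orientable six-dimensional polyhedron which satisfies all of Smith's
conditions and is not the fixed set of any continuous action of $\Z/p$ on any
orientable manifold. Both proofs treat the free part of an action as an open
manifold whose end is controlled over the fixed set.
\end{abstract}

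\section{Introduction}

Let $G$ be the circle or a cyclic group of prime order $p$, acting
continuously on a sphere. The theorems of Smith, and their extensions by
Conner and Floyd, say that homology cannot tell the fixed set from that of a
linear action \cite{Smith,Borel}. The fixed set is a homology manifold and has
the homology of a sphere, where the coefficients are $\Z$ for the circle and
$\F_p$ for $\Z/p$. We call such a space a \emph{homology sphere}. The
conclusion is purely homological. For example, a fixed set need not be locally
simply connected, so it need not be a Euclidean neighborhood retract (ENR).

It is natural to ask whether every homology sphere occurs. Quinn made this
question precise in his list of problems on homology manifolds
\cite[Section 4]{QuinnProblems}, where he emphasized the case of fixed sets
that are not ENRs. His Problem 4.2 asks whether every $\F_p$-acyclic
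$\F_p$-homology manifold, properly embedded in $\R^n$ with even codimension,
becomes the fixed set of an action of $\Z/p$ on some $\R^{n+2k}$. His Problem
4.4 asks which integral homology submanifolds satisfying Smith's conditions
are fixed sets of semifree circle actions. Our purpose is to answer the first
question, and to solve the stable form of the second for actions on spheres.

The first main result is that \emph{a space is the fixed set of a circle
action on some sphere if and only if it is an integral homology sphere}
(Theorem \ref{thm:circle}). The action can be taken semifree, and the
codimension can be any even number $\geq 4$. In large codimension the
embedding of the fixed set can be prescribed (Corollary \ref{cor:embedded}).
The second main result is that \emph{for every odd prime $p$ there is an
orientable polyhedral $\F_p$-homology $6$-sphere which is not the fixed set of
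any action of $\Z/p$ on an orientable topological manifold} (Theorem
\ref{thm:odd}). Removing a point gives a negative answer to Problem 4.2
(Corollary \ref{cor:quinn}). No tameness is assumed of the actions or of the
embedding of the fixed set.

We take the term infinitesimal control from the description of the structure group due to
Weinberger, Xie and Yu \cite{WXY}. They replace closed manifolds homotopy
equivalent to $X$ by manifolds with a cylindrical end, along which all
homotopies become infinitesimally small when measured in $X$. In this
description $X$ is only a place where sizes are measured. They use it to show
that the higher rho invariant is additive, and they match it with the
periodicity map of Cappell and Weinberger \cite{CW87}, which thickens in
codimension three and then pulls back the Hopf fibration.

We similarly measure sizes in a homology sphere $Y$ in place of $X$. The cylinder
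$Y\times[1,\infty)$ is now useless, because it inherits the wild local
fundamental groups of $Y$. We replace it by a telescope $T$ of polyhedral
neighborhoods of $Y$. The key observation is that $T$ is locally contractible
at infinity and still satisfies Poincar\'e duality with infinitesimal control.
Thus the local fundamental groups of $Y$ never enter. The Hopf construction
over $T$ produces the free part of the action, and $Y$ is added at infinity.

For $\Z/p$ we argue in the opposite direction. The end of the free part has a
secondary invariant of higher rho type, which we define by capping off a
disjoint union of copies of the end. We retain its integral refinement, in the
$L$-theory of the cyclotomic integers with $p$ inverted, and we compute the
residue at $p$ in terms of the fixed set. If the fixed set maps to the Klein
bottle, a symmetry forces the relevant signatures to vanish. Hilbert
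reciprocity then forces the residue to vanish. This is a restriction on the
fixed set which Smith theory does not see.

The converse of Smith theory was first studied by Jones, for finite complexes
\cite{Jones71} and for PL actions on discs \cite{Jones86}; see also Cappell
and Weinberger \cite{CW91}. Jones found that a PL fixed set is subject to a
further condition on a characteristic class. Our obstruction is of the same
nature, and we do not claim that the existence of a PL obstruction is new.
Quinn expected better realization results for topological actions
\cite[Section 4]{QuinnProblems}. What we show is that an obstruction persists
for all of them, although equivariant transversality is not available. The
link between the $G$-signature and the mod $p$ Witt class of the fixed set
goes back to work such as \cite{AHV}, and the use of tori in place of
transversality goes back to Novikov \cite{Novikov}.

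For ENR homology manifolds, including the nonresolvable ones of \cite{BFMW},
realization as fixed sets can be studied with mapping cylinder neighborhoods;
see \cite{Weinberger}. Outside this class, particular examples of fixed sets
were known, such as the boundaries of the Davis manifolds studied by Fischer
\cite{Fischer}. Bounded surgery on the cone over an ENR homology manifold is
due to Ferry and Pedersen \cite{FP}, and cones over wilder spaces appear in
\cite{DFW}. Three cases are not decided here: involutions, circle actions with
fixed set of codimension two, and circle actions on manifolds other than
spheres and Euclidean spaces.

Here is the plan of the paper. Section \ref{sec:prelim} collects the results
that we quote. In Section \ref{sec:control} we construct the telescope and
prove controlled duality for it. In Section \ref{sec:circle} we construct the
circle actions. In Section \ref{sec:signature} we derive the obstruction for
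$\Z/p$, and in Section \ref{sec:example} we give the counterexamples. The
appendix reduces infinitesimal control to bounded control.

\section{Preliminaries}\label{sec:prelim}

In this section, we fix terminology and state some known theorems. Cohomology
means sheaf cohomology, and $\Lambda$ denotes $\Z$ or $\F_p$. All actions are
continuous, and manifolds have no boundary unless one is mentioned.

\begin{definition}
A locally compact separable metric space $Y$ of finite covering dimension is a
\emph{$\Lambda$-homology $n$-manifold} if it is cohomologically locally
connected over $\Lambda$, and its sheaves of local Borel--Moore homology
vanish in degrees $\neq n$ and are locally constant with stalk $\Lambda$ in
degree $n$. It is a \emph{$\Lambda$-homology $n$-sphere} if moreover it is
compact and $H^*(Y;\Lambda)\cong H^*(S^n;\Lambda)$. The empty set is a
$(-1)$-sphere.
\end{definition}

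These are the cohomology manifolds of \cite[Chapter I]{Borel}; see also
\cite[V.16]{Bredon}. A $\Z$-homology $n$-sphere $Y$ with $n\leq 1$ is a
standard sphere. For $n\geq 1$ it is connected and locally connected, and it
has the following two properties.
\begin{enumerate}[(H1)]
\item For each nonempty connected open set $U$, the map $H^n_c(U)\to H^n(Y)$
is an isomorphism.
\item Each open neighborhood $U$ of a point contains an open neighborhood $V$
of that point such that $H^q_c(V)\to H^q_c(U)$ is zero for all $q\neq n$.
\end{enumerate}

\begin{theorem}[{\cite[Chapters III--VI]{Borel}}]\label{thm:smith}
The fixed set of a circle action on a sphere is a $\Z$-homology sphere. The
fixed set of an action of $\Z/p$ on a sphere is an $\F_p$-homology sphere. If
$p$ is odd and $\Z/p$ acts on an orientable manifold, then each component of
the fixed set is an orientable $\F_p$-homology manifold of even codimension.
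\end{theorem}

We will recognize spheres by means of the following results.

\begin{theorem}\label{thm:recog}
Let $\Sigma$ be a compact connected metric space of finite dimension.
\begin{enumerate}[\rm(a)]
\item \textup{(Eilenberg--Wilder \cite{EW})} Let $P\subset\Sigma$ be open and
dense. Suppose that each neighborhood $U$ of each point of $\Sigma$ contains a
neighborhood $V$ such that all maps $S^0\to V\cap P$ and $S^1\to V\cap P$ are
null-homotopic in $U\cap P$. Then $\Sigma$ is locally $1$-connected, and each
map from a compact polyhedron of dimension $\leq 2$ to $\Sigma$ is a uniform
limit of maps to $P$.
\item \textup{(Hurewicz \cite{Hurewicz}; cf.\ \cite[Section
5]{QuinnProblems})} If $\Sigma$ is locally $1$-connected and cohomologically
locally connected over $\Z$, then it is an ENR.
\item \textup{(Quinn \cite{Quinn87}, Edwards \cite{Daverman})} Suppose that
$\Sigma$ is an ENR $\Z$-homology manifold of dimension $\geq5$, that some
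nonempty open subset is a manifold, and that any two maps $D^2\to\Sigma$ can
be approximated by maps with disjoint images. Then $\Sigma$ is a manifold.
\end{enumerate}
\end{theorem}

Finally, let $Z$ be a proper metric space. A \emph{bounded complex} over $Z$
is a finite-dimensional locally finite complex $X$ with a proper map to $Z$,
whose cells have uniformly bounded diameter in $Z$. We call it \emph{boundedly
simply connected} if its image is $r$-dense for some $r$, and if for each $r$
there is an $r'$ such that maps $S^0\to X$ and $S^1\to X$ of diameter $\leq r$
have null-homotopies of diameter $\leq r'$. A pair $(X,\partial X)$ of such
complexes is a \emph{bounded Poincar\'e pair} of dimension $d$ if the cap
products with a class in $H^{\mathrm{lf}}_d(X,\partial X)$ and with its
boundary are chain homotopy equivalences, with inverses and homotopies of
bounded propagation in $Z$.

\begin{theorem}[{Bounded $\pi$-$\pi$ theorem, \cite{FP}}]\label{thm:pipi}
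Let $(X,\partial X)$ be a bounded Poincar\'e pair of dimension $d\geq6$ over
$Z$, with $X$ and $\partial X$ both boundedly simply connected. Then each
proper degree one normal map from a $d$-manifold with boundary to
$(X,\partial X)$ is normally bordant to a bounded homotopy equivalence of
pairs.
\end{theorem}

\section{Infinitesimal control over a homology sphere}\label{sec:control}

Throughout this section, $Y$ is a $\Z$-homology $n$-sphere with $n\geq2$. We
construct the open manifold that will be the orbit space of the free part of a
circle action.

\subsection{The telescope}

Embed $Y$ in some $\R^d$. Choose compact polyhedral neighborhoods
$K_0\supset K_1\supset\cdots$ with intersection $Y$, where $K_0$ is convex.
Put
\[
T=\bigcup_{j\geq0}K_j\times[2^{-j-1},1],\qquad
\overline T=T\cup(Y\times\{0\})\subset\R^{d+1}.
\]
Then $\overline T$ is compact, and we identify $Y$ with $\overline T-T$. Give
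$T$ a locally finite triangulation whose simplices have Euclidean diameters
tending to zero. A \emph{box} about $y\in Y$ is a set
\[
O=\overline T\cap\big(B\times[0,2^{-j})\big),
\]
where $B$ is an open ball about $y$ contained in $K_j$. Boxes form a
neighborhood basis of $y$ in $\overline T$.

\begin{lemma}\label{lm:box}
The spaces $T$ and $\overline T$ are contractible, and so are $O$ and
$O\cap T$ for each box $O$. The connecting maps are isomorphisms
\[
\widetilde H^{q-1}(Y)\cong H^q_c(T),\qquad
H^{q-1}_c(O\cap Y)\cong H^q_c(O\cap T).
\]
\end{lemma}

\begin{proof}
Raising the last coordinate deforms $T$ and $\overline T$ onto
$K_0\times\{1\}$. It deforms $O$ and $O\cap T$ onto the convex set
$B\times[2^{-j-1},2^{-j})$. The fibers of the projection $O\to B$ are
half-open intervals, so $H^*_c(O)=0$ by the Leray spectral sequence. Now use
the exact sequences of the pairs $(\overline T,Y)$ and $(O,O\cap Y)$.
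\end{proof}

The next definition is analogous to the infinitesimal control of
\cite[Section 3.1]{WXY}, with $T$ in place of a cylinder.

\begin{definition}
A set $E\subset T\times T$ is \emph{controlled} if, for each $\varepsilon>0$,
the set $\{(a,b)\in E: |a-b|\geq\varepsilon\}$ is relatively compact in
$T\times T$. Let $X$ and $X'$ have proper maps $c$ and $c'$ to $T$. A map
$f\colon X\to X'$ is \emph{infinitesimally controlled} if the set of pairs
$(c(x),c'f(x))$ is controlled. A homotopy is infinitesimally controlled if it
is so as a map on $X\times[0,1]$. A homomorphism between groups of finite
simplicial chains or cochains of $T$ is infinitesimally controlled if the
pairs of barycenters with nonzero matrix coefficient form a controlled set.
\end{definition}

We will pass from local statements to controlled ones as follows. Suppose that
an object of some finite size is to be chosen for each simplex of $T$, and
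that a choice is always possible. Suppose that for each $y\in Y$ and
$\varepsilon>0$, all simplices close enough to $y$ admit a choice of size
$<\varepsilon$. Since $Y$ is compact, all but finitely many simplices then
admit such a choice. If for the $i$-th simplex we choose within $2^{-i}$ of
the infimum, the sizes tend to zero. We refer to this as \emph{choosing
economically}.

\subsection{Poincar\'e duality and surgery}

By Lemma \ref{lm:box}, $H^*_c(T)$ is $\Z$, concentrated in degree $n+1$. Hence
for every abelian group $\pi$,
\begin{equation}\label{eq:lf}
H^{\mathrm{lf}}_{n+1}(T;\pi)\cong\pi,\qquad
H^{\mathrm{lf}}_q(T;\pi)=0\quad\text{for }q\neq n+1.
\end{equation}
Let $[T]$ be a locally finite simplicial cycle generating
$H^{\mathrm{lf}}_{n+1}(T;\Z)$.

\begin{proposition}\label{prop:duality}
The cap product $[T]\cap-\colon C_c^{n+1-*}(T)\to C_*(T)$ is a chain homotopy
equivalence, with infinitesimally controlled inverse and homotopies.
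\end{proposition}

\begin{proof}
Define the cap product by the Alexander--Whitney formula, so that it is
infinitesimally controlled. Let $\mathcal C$ be its mapping cone. It suffices
to find an infinitesimally controlled contraction of $\mathcal C$.

The groups $H^{n+1-q}_c(T)$ and $H_q(T)$ vanish for $q\neq0$. For $q=0$ they
are identified with $\Z$ by evaluation on $[T]$ and by the augmentation, and
the cap product respects these identifications. Thus $\mathcal C$ is acyclic.

Now let $O$ run through the boxes about a point $y$. By Lemma \ref{lm:box} and
(H2), the inverse systems $H^{n+1-q}_c(O\cap T)$ and $H_q(O\cap T)$ are
pro-zero for $q\neq0$. For $q=0$, evaluation and augmentation are
pro-isomorphisms to $\Z$. For the first system this follows from (H1), since
$y$ has a basis of connected neighborhoods in $Y$. The simplices near $y$ are
small, so these systems can be computed with finite simplicial cochains and
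chains supported near $y$. Therefore the homology of $\mathcal C$ is pro-zero
at $y$. That is, each neighborhood $U$ of $y$ contains a neighborhood $V$ such
that every cycle of $\mathcal C$ supported in $V$ bounds a chain supported in
$U$.

The complex $\mathcal C$ is free and lives in finitely many degrees. We define
a contraction $s$ by ascending induction on the degree. For a basis element
$e$, the chain $e-s\partial e$ is a cycle. By induction, its support tends to
$y$ when $e$ does. Let $s(e)$ be a chain bounding this cycle, chosen
economically, where the size is the diameter of $e\cup\operatorname{supp}s(e)$.
Then $s$ is infinitesimally controlled.
\end{proof}

\begin{lemma}\label{lm:normal}
There is a stably framed smooth $(n+1)$-manifold $M$ with a proper map
$M\to T$ taking the fundamental class to $[T]$.
\end{lemma}

\begin{proof}
Embed $T$ as a closed subpolyhedron of some $\R^\ell$ with $\ell>n+2$, and let
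$N$ be a regular neighborhood with a proper deformation retraction to $T$.
Then $H^q(N,\partial N;\pi)\cong H^{\mathrm{lf}}_{\ell-q}(T;\pi)$. By
\eqref{eq:lf}, these groups vanish for $q>\ell-n-1$. Obstruction theory
therefore represents the class dual to $[T]$ by a map
$(N,\partial N)\to(S^{\ell-n-1},*)$. Take $M$ to be the transverse inverse
image of a point other than $*$.
\end{proof}

\begin{proposition}\label{prop:Q}
There is an $(n+3)$-manifold $Q$ with a proper map $Q\to T\times S^2$ which
is a homotopy equivalence, with infinitesimally controlled inverse and
homotopies.
\end{proposition}

\begin{proof}
By Lemma \ref{lm:metric}, there is a proper, uniformly contractible metric
$\varrho$ on $T$ with the following two properties. The simplices and the maps
of Proposition \ref{prop:duality} are bounded for $\varrho$, and everything
bounded for $\varrho$ is infinitesimally controlled. Thus
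$(T\times D^3,T\times S^2)$ is a bounded Poincar\'e pair of dimension
$n+4\geq6$ over $(T,\varrho)$. Both of its members are boundedly simply
connected. Lemma \ref{lm:normal} gives a proper degree one normal map
\[
(M\times D^3,M\times S^2)\to(T\times D^3,T\times S^2),
\]
with trivial bundle on the target. Apply Theorem \ref{thm:pipi}, and let $Q$
be the boundary of the resulting manifold.
\end{proof}

\section{Fixed sets of circle actions}\label{sec:circle}

In this section, we form a circle bundle over $Q$, add $Y$ at infinity, and
show that the result is a sphere.

Let $X$ be a finite-dimensional locally compact separable metric space with a
proper map $c\colon X\to T$. We topologize the disjoint union $X\cup Y$ so
that $X$ is open and the sets $c^{-1}(O\cap T)\cup(O\cap Y)$, for boxes $O$
about $y$, form a neighborhood basis of $y$. This space is compact, metrizable
and finite-dimensional. Infinitesimally controlled maps and homotopies extend
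continuously by the identity of $Y$.

Let $P\to Q$ be the pullback of the Hopf bundle $T\times S^3\to T\times S^2$,
and put
\[
\Sigma=P\cup Y,\qquad \Sigma_0=(T\times S^3)\cup Y.
\]
The map $P\to T$ is constant on orbits. Hence the free circle action on $P$
extends to a continuous action on $\Sigma$ with fixed set $Y$.

\begin{proposition}\label{prop:sphere}
The space $\Sigma$ is homeomorphic to $S^{n+4}$.
\end{proposition}

\begin{proof}
Lift the homotopies of Proposition \ref{prop:Q} to the circle bundles. This
does not change their tracks in $T$. It follows that $P\to T\times S^3$ is a
homotopy equivalence with infinitesimal control. It extends to a homotopy
equivalence $\Sigma\to\Sigma_0$ in which all maps and homotopies fix $Y$
pointwise and keep the complement of $Y$ off $Y$. In particular $P$ is dense
in $\Sigma$. The local properties used below hold at the points of $P$ and
$T\times S^3$ where they are needed. At points of $Y$ they are preserved by
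such an equivalence, so we may check them in $\Sigma_0$.

For each box $O$, the space $(O\cap T)\times S^3$ is simply connected. By
Theorem \ref{thm:recog}(a), $\Sigma$ and $\Sigma_0$ are locally $1$-connected,
and loops and discs in $\Sigma$ can be pushed into $P$. Since $P\simeq S^3$,
the space $\Sigma$ is simply connected. Since $P$ is a manifold of dimension
at least $6$, any two discs in $\Sigma$ can be made disjoint by general
position.

Let $\kappa\colon\Sigma_0\to\overline T$ be the projection. Its fiber is $S^3$
over $T$ and a point over $Y$. For compact $L\subset\overline T$, the Leray
spectral sequence becomes an exact sequence
\[
\cdots\to H^q(L)\to H^q(\kappa^{-1}L)\to H^{q-3}(L,L\cap Y)\to\cdots.
\]
Both $\overline T$ and $Y$ are cohomologically locally connected. Letting $L$
shrink to a point of $Y$, we see that the same holds for $\Sigma_0$. By
Theorem \ref{thm:recog}(b), $\Sigma_0$ and $\Sigma$ are ENRs. Taking
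$L=\overline T$ gives $\widetilde H^q(\Sigma_0)\cong\widetilde H^{q-4}(Y)$.
Hence $\Sigma$ is homotopy equivalent to $S^{n+4}$.

For a box $O$ we have $H^*_c(O)=0$. The analogous sequence with compact
supports, together with Lemma \ref{lm:box}, gives isomorphisms
\[
H^q_c(\kappa^{-1}O)\cong H^{q-3}_c(O\cap T)\cong H^{q-4}_c(O\cap Y)
\]
which are natural in $O$. By (H1), (H2) and universal coefficients, the local
homology of $\Sigma_0$ at a point of $Y$ is $\Z$, concentrated in degree
$n+4$. So $\Sigma$ is an ENR homology $(n+4)$-manifold. By Theorem
\ref{thm:recog}(c) it is a manifold, and by the topological Poincar\'e theorem
\cite{Newman} it is a sphere.
\end{proof}

We arrive at the first main theorem.

\begin{theorem}\label{thm:circle}
A space is homeomorphic to the fixed set of a circle action on a sphere if and
only if it is a $\Z$-homology sphere. Moreover, each $\Z$-homology $n$-sphere
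is the fixed set of a semifree circle action on $S^{n+2k}$, for every
$k\geq2$.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{thm:smith}. If $n\leq1$, use a linear action. If
$n\geq2$, Proposition \ref{prop:sphere} gives the case $k=2$. For $k>2$, take
the join with the standard free action on $S^{2k-5}$.
\end{proof}

\begin{corollary}\label{cor:embedded}
Let $Y\subset S^d$ be a $\Z$-homology $n$-sphere, embedded in any way. For all
sufficiently large $N\equiv n\pmod2$, there is a semifree circle action on
$S^N$ whose fixed set is the given subset $Y\subset S^d\subset S^N$.
\end{corollary}

\begin{proof}
The given copy of $Y$ lies in a standard $S^d$, and the fixed set constructed
above lies in a standard $S^{n+4}$. After removing a point from $S^N$, we may
place the two copies in $\R^{d+1}\times0$ and $0\times\R^{N-d-1}$. By Klee's
trick, a homeomorphism between them extends to $\R^N$: extend it and its
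inverse by Tietze's theorem, and compose the two resulting shears. Now
conjugate the action.
\end{proof}

Removing a fixed point gives the corresponding statement for Euclidean spaces.
Restricting the action shows that every $\Z$-homology sphere is the fixed set
of an action of $\Z/p$ on a sphere. We now turn to $\F_p$-homology spheres.

\section{A secondary signature for actions of odd prime order}
\label{sec:signature}

In this section, we derive a necessary condition on six-dimensional fixed
sets. We fix an odd prime $p$ and write $G=\Z/p$. We also fix an odd integer
$k\geq3$ and put $m=2k+6$, so that $m\equiv0\pmod4$.

\subsection{$L$-groups of cyclotomic rings}

Put $\zeta=e^{2\pi i/p}$, $R=\Z[\zeta]$ and $A=R[\Z^2]=R[x^{\pm1},y^{\pm1}]$.
The involution inverts $\zeta$, $x$ and $y$. The element
$\delta=\zeta-\zeta^{-1}$ generates the unique prime of $R$ over $p$. It
satisfies $\bar\delta=-\delta$, and $R/\delta=\F_p$.

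All rings below are regular noetherian $R$-algebras. They contain the element
$c=-(\zeta+\cdots+\zeta^{(p-1)/2})$, which satisfies $c+\bar c=1$. Over such a
ring $S$, quadratic and symmetric structures coincide and are determined by
the homotopy class of the duality map \cite[Section 3]{Ranicki80}. So the
projective $L$-group $L_j(S)$ is the cobordism group of perfect complexes $C$
with a hermitian isomorphism $C\to C^\vee[-j]$ in the derived category. We use
three standard constructions.

\begin{enumerate}[(L1)]
\item \emph{Laurent splitting} \cite{Ranicki92}. For $S=R$, $R[1/p]$ or
$\F_p$, the products with the symmetric signatures of a point, the two
coordinate circles and the torus $\TT^2$ give an isomorphism
\[
L_j(S)\oplus L_{j-1}(S)\oplus L_{j-1}(S)\oplus L_{j-2}(S)\cong L_j(S[\Z^2]),
\]
which is natural in $S$. The decorations do not change, because negative
$K$-groups of regular rings vanish. We write $h\times\TT^2$ for the last
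product and $\tp$ for the projection to the last summand. Let $\theta$ be the
automorphism which fixes $x$ and inverts $y$. It reverses the orientation of
$\TT^2$, so $\tp(\theta s)=-\tp(s)$.

\item \emph{Localization} \cite[Chapter 3]{Ranicki81}. For $B=R$ or $A$, let
$L_j(B;p)$ be the cobordism group of Poincar\'e complexes over $B$ whose
cohomology is $p$-primary torsion. There is an exact sequence
\[
L_j(B)\to L_j(B[1/p])\xrightarrow{\ \partial\ }L_{j-1}(B;p).
\]
If a hermitian map $C\to C^\vee[-j]$ over $B$ becomes invertible over
$B[1/p]$, then $\partial$ of its class is the class of its mapping cone.

\item \emph{Transfer}. For a perfect complex $C$ over $B/\delta$, the
resolution $B\xrightarrow{\delta}B$ identifies the $B$-dual of $C$ with its
$B/\delta$-dual shifted by $[-1]$. This exchanges hermitian and skew-hermitian
forms, since $\bar\delta=-\delta$. A shift by the odd number $k$ exchanges
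them again. Thus $C\mapsto C[-k]$ defines
\[
\iota\colon L_j(B/\delta)\to L_{j+2k-1}(B;p).
\]
\end{enumerate}
The maps $\partial$ and $\iota$ commute with the product with $\TT^2$, up to
sign. The group $L_4(\F_p)$ is the Witt ring $W(\F_p)$, and
$L_5(\F_p)=L_6(\F_p)=0$.

\begin{lemma}\label{lm:arith}
\begin{enumerate}[\rm(a)]
\item The map $\iota\colon W(\F_p)\to L_{m-3}(R;p)$ is injective, and its
image lies in the image of $\partial$.
\item If $h\in L_{m-2}(R[1/p])$ has finite order, then $\part{}h=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $L_{m-2}(R[1/p])$ is the Witt group of nonsingular skew-hermitian
forms. Since $R$ is a Dedekind ring, $L_{m-3}(R;p)$ is the Witt group of
skew-hermitian linking forms on finite $p$-primary modules
\cite[Section 4.2]{Ranicki81}. By d\'evissage, $\phi\mapsto\delta^{-1}\phi$
identifies $W(\F_p)$ with this group, and this identification is $\iota$ up to
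sign. The map $\partial$ is the second residue at $\delta$. The residues of
the rank one forms $\langle\zeta^a-\zeta^{-a}\rangle$, for $0<a<p$, are all
the rank one forms over $\F_p$. This proves (a).

For (b), represent $h$ by a form and multiply it by $\delta$. The resulting
hermitian form has signature zero at every real place of
$\Q(\zeta+\zeta^{-1})$. So its rank is an even number $2r$, and its
discriminant $\Delta=(-1)^r\det$ is totally positive. At a finite place not
over $p$, the form is unimodular and the extension
$\Q(\zeta)/\Q(\zeta+\zeta^{-1})$ is unramified, so $\Delta$ is a local norm.
Only one place lies over $p$. By Hilbert reciprocity, $\Delta$ is a local norm
there too, and hence it is a global norm. Hermitian forms over $\Q(\zeta)$ are
classified by rank, discriminant and signatures \cite[Chapter 10]{Scharlau}.
Thus the form is hyperbolic over $\Q(\zeta)$, and its residue is zero.
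\end{proof}

\begin{proposition}\label{prop:algebra}
Let $s\in L_m(A[1/p])$ and $w\in W(\F_p)$. If $\theta s=s$ and
$\partial s=\iota(w\times\TT^2)$, then $w=0$.
\end{proposition}

\begin{proof}
By (L1) we have $2\tp(s)=0$. So $\partial\tp(s)=0$ by Lemma \ref{lm:arith}(b).
By Lemma \ref{lm:arith}(a), there is an $h\in L_{m-2}(R[1/p])$ with
$\partial h=\pm\iota(w)$ and $\partial(s-h\times\TT^2)=0$. Then
$s-h\times\TT^2$ comes from $L_m(A)$. By naturality, $\tp(s)-h$ comes from
$L_{m-2}(R)$. Therefore $\pm\iota(w)=\partial h=\partial\tp(s)=0$, and so
$w=0$.
\end{proof}

\subsection{The signature of the free part and its residue}

Let $F$ be a compact polyhedral $\F_p$-homology $6$-manifold with an
$\F_p$-orientation and a map to $\TT^2$. By (L1), its symmetric signature in
$L_6(\F_p[\Z^2])$ equals $w(F)\times\TT^2$ for a unique $w(F)\in W(\F_p)$.
Multiplying the orientation by $u\in\F_p^\times$ multiplies $w(F)$ by
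$\langle u\rangle$.

\begin{lemma}\label{lm:fiber}
If the map $F\to\TT^2$ is PL, then $w(F)$ is the Witt class of the mod $p$
intersection form of a generic fiber.
\end{lemma}

\begin{proof}
Generic inverse images under PL maps have product neighborhoods, so they are
again $\F_p$-homology manifolds. Hence bordism of $\F_p$-oriented polyhedral
$\F_p$-homology manifolds is a homology theory. It follows that $F$ is bordant
over $\TT^2$ to the disjoint union of $(\text{generic fiber})\times\TT^2$ and
cycles which map into the coordinate circles. The symmetric signature is a
bordism invariant, and that of the latter cycles comes from
$L_6(\F_p[\Z])=0$.
\end{proof}

For the rest of this subsection, $M$ is a closed oriented topological
$m$-manifold with an action of $G$ and an invariant map to $\TT^2$. We assume
that the fixed set $F$ is homeomorphic to an orientable polyhedral
$\F_p$-homology $6$-manifold. Nothing is assumed about its embedding. Since
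$p$ is odd, $G$ preserves the orientation of $M$.

Let $q\colon M\to X=M/G$ be the quotient map, and let $j\colon U=X-F\to X$ be
the inclusion. The space $U$ is an oriented manifold. The map to $\TT^2$
defines a local system $\mathcal A$ on $X$ of free $A$-modules of rank one.
Let $\mathcal A_\zeta$ be its restriction to $U$, twisted by the character of
$G$ which sends a generator $g$ to $\zeta$. Put
\[
\mathcal K=j_!\mathcal A_\zeta,\qquad
\mathcal E=(\mathcal A/\delta\mathcal A)|_F,
\]
where sheaves on $F$ are extended by zero. Let $\DD$ be Verdier duality for
complexes of sheaves of $A$-modules on $X$ \cite[Chapter III]{KS}, composed
with the involution. Then $R\Gamma(X;\DD\mathcal F)=R\Gamma(X;\mathcal
F)^\vee$. The orientation and the standard form on $\mathcal A_\zeta$ give a
hermitian map
\[
\varphi\colon\mathcal K\to Rj_*\mathcal A_\zeta=\DD\mathcal K[-m].
\]
Its cone $\mathcal D$ is the restriction of $Rj_*\mathcal A_\zeta$ to $F$.

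\begin{lemma}\label{lm:stalks}
The sheaf $\mathcal H^i(\mathcal D)$ is isomorphic to $\mathcal E$ for
$i=1,3,\dots,2k-1$, and it is zero for all other $i$.
\end{lemma}

\begin{proof}
Let $\mathcal B^b$ be the restriction to $F$ of the $b$-th direct image of
$q^*\mathcal A$ under $M-F\to M$. There is a Cartan--Leray spectral sequence
of sheaves
\[
E_2^{a,b}=H^a(G;\mathcal B^b\otimes\zeta)\Longrightarrow
\mathcal H^{a+b}(\mathcal D).
\]
By Alexander duality in $M$, we have $\mathcal B^0=\mathcal A|_F$, and for
$b>0$ the sheaf $\mathcal B^b$ is the local homology sheaf of $F$ in degree
$m-1-b$ with coefficients in $\mathcal A$. The group $G$ acts trivially on
these sheaves, because it fixes $F$ and preserves the orientation of $M$. So
$E_2^{a,b}$ is the kernel of $\zeta-1$ on $\mathcal B^b$ for even $a$, and the
cokernel for odd $a$.

The integral local homology groups of the polyhedron $F$ are $\Z$ in degree
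$6$, and they are finite of order prime to $p$ in the other degrees. Since $F$
is orientable over $\F_p$, we find that $E_2^{a,b}\cong\mathcal E$ for odd
$a\geq1$ and $b\in\{0,2k-1\}$, and that all other terms vanish. The only
differentials are the maps $E^{a,2k-1}\to E^{a+2k,0}$. They commute with the
periodicity given by a generator of $H^2(G;\Z)$. For large $a$ they are
isomorphisms, because $\mathcal D$ is bounded. Hence they are isomorphisms for
all odd $a$, and the lemma follows.
\end{proof}

Call a bounded complex $\mathcal F$ \emph{admissible} if
$\mathcal F\to\DD\DD\mathcal F$ is an isomorphism and $R\Gamma(X;\mathcal F)$
is perfect. Admissible complexes form a triangulated category with duality.
Local systems with finitely generated stalks on closed manifolds and on
compact polyhedra have the two properties \cite[Sections 3.4 and 8.1]{KS}, and
these properties pass to proper direct images. In particular, $\mathcal E$ and
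the truncations of $\mathcal D$ are admissible.

\begin{lemma}\label{lm:admissible}
The sheaf $\mathcal K$ is admissible.
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the direct image under $q$ of the kernel of
$q^*\mathcal A\to q^*\mathcal A|_F$. It is admissible by the preceding
remarks. It is the extension by zero of a local system on $U$ with fiber
$A[G]$. The kernel and cokernel of $g-\zeta$ on $A[G]$ are both free of rank
one over $A$, with $g$ acting as $\zeta$. So there is an exact sequence
\[
0\to\mathcal K\to\mathcal P\to\mathcal P\to\mathcal K\to0.
\]
It gives a morphism $\mathcal K\to\mathcal K[2]$ with admissible cone. It
follows that the cone of $\mathcal K\to\DD\DD\mathcal K$ is isomorphic to its
own shift by two. This cone is bounded, so it is zero. It also follows that
$H^i(X;\mathcal K)\to H^{i+2}(X;\mathcal K)$ has finitely generated kernel. By
descending induction, each $H^i(X;\mathcal K)$ is finitely generated. Since
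$A$ is regular, $R\Gamma(X;\mathcal K)$ is perfect.
\end{proof}

By Lemma \ref{lm:stalks}, the map $\varphi$ is an isomorphism once $p$ is
inverted.

\begin{definition}
The \emph{signature of the free part} is the class $\sigma(M)\in L_m(A[1/p])$
of the complex $R\Gamma(X;\mathcal K)[1/p]$, with the form induced by
$\varphi$.
\end{definition}

\begin{proposition}\label{prop:residue}
For some $\F_p$-orientation of $F$, we have
$\partial\sigma(M)=\iota(w(F)\times\TT^2)$.
\end{proposition}

\begin{proof}
Inverting $2$ does not affect $p$-primary torsion, so we may do this and use
the calculus of \cite{Balmer}. As the cone of a hermitian map between
admissible complexes, $\mathcal D$ carries a nonsingular form for the duality
$\mathcal F^*=\DD\mathcal F[1-m]$. The functor $R\Gamma$ preserves duality and
cones, so $\partial\sigma(M)$ is the class of $R\Gamma(X;\mathcal D)$.

The sheaf $\mathcal E$ is the cone of $\delta$ on $\mathcal A|_F$. An
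$\F_p$-orientation of $F$ therefore gives $\DD\mathcal E\cong\mathcal E[5]$,
that is,
\begin{equation}\label{eq:dualE}
(\mathcal E[-i])^*\cong\mathcal E[-(2k-i)].
\end{equation}
Put $\mathcal L=\tau_{<k}\mathcal D$. By Lemma \ref{lm:stalks} and
\eqref{eq:dualE}, the complex $\mathcal L^*$ lies in degrees $>k$, and
$(\tau_{\geq k}\mathcal D)^*$ lies in degrees $\leq k$. Hence
$\mathcal D\cong\mathcal D^*\to\mathcal L^*$ is the truncation map
$\mathcal D\to\tau_{>k}\mathcal D$. In particular $\mathcal L$ is isotropic,
and algebraic surgery on it \cite[Section 4]{Balmer} gives a Witt equivalence
from $\mathcal D$ to
\[
\mathcal H^k(\mathcal D)[-k]\cong\mathcal E[-k].
\]
Here we have used that $k$ is odd. All complexes involved are admissible and
$p$-primary torsion, so $R\Gamma$ turns this equivalence into an equality in
$L_{m-1}(A;p)$.

It remains to identify the form on $\mathcal E[-k]$. On each component of $F$,
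it differs from the hermitian form \eqref{eq:dualE} by a self-conjugate unit
of $\F_p[\Z^2]$. The units of this ring are the monomials, and the
self-conjugate ones are the nonzero constants. So the form is
\eqref{eq:dualE} for a suitable orientation. With this form,
$R\Gamma(X;\mathcal E[-k])$ is by definition the transfer of the symmetric
complex of $F$ over $\F_p[\Z^2]$.
\end{proof}

\subsection{Maps to the Klein bottle}

Let $\KB$ be the quotient of $\R^2$ by the group generated by
\[
a(s,t)=(s+1,-t),\qquad b(s,t)=(s,t+1).
\]
Its orientation cover is $\TT^2$, with generators $x=a^2$ and $y=b$. The deck
transformation induces the automorphism $\theta$.

\begin{theorem}\label{thm:obstruction}
Let $F$ be a compact connected polyhedral $\F_p$-homology $6$-manifold which
is homeomorphic to the fixed set of an action of $G$ on an orientable
topological manifold. Let $F'$ be a connected finite cover of $F$, and let
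$f\colon F'\to\KB$ be a PL map which is surjective on fundamental groups. Then
the mod $p$ intersection form of a generic fiber of $f$ is zero in $W(\F_p)$.
\end{theorem}

Here the fiber is oriented by an orientation of $F'$, which exists by Theorem
\ref{thm:smith}, and a local orientation of $\KB$. The conclusion does not
depend on these choices.

\begin{proof}
The codimension of $F$ is even. After multiplying by copies of a faithful
two-dimensional representation, we may assume that the ambient manifold has
dimension $m=2k+6$ with $k\geq3$ odd. Since $F$ is an absolute neighborhood
retract, it is a retract of a neighborhood in the orbit space. So it has an
invariant open neighborhood with an invariant retraction to $F$. Pull back the
cover $F'\to F$ along this retraction. We obtain an oriented $G$-manifold
$M_0$ with fixed set $F'$, and an invariant map $M_0\to\KB$ extending $f$.

Next we cap off the end of the free part. Choose an invariant function
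$M_0\to[0,\infty)$ which vanishes exactly on $F'$ and has compact sublevel
sets near $0$. Apply topological transversality \cite{KirbySiebenmann,FQ} to
this function on the manifold $(M_0-F')/G$. This gives a compact invariant
neighborhood $N$ of $F'$ which is a manifold with boundary. The quotient
$\partial N/G$ defines a class in the oriented topological bordism group
$\Omega_{m-1}(BG\times\KB)$. Consider the inclusion followed by the transfer,
\[
\Omega_{m-1}(\KB)\to\Omega_{m-1}(BG\times\KB)\to\Omega_{m-1}(\KB).
\]
The composite is multiplication by $p$, and the first map is an isomorphism
after inverting $p$. So the kernel of the transfer is $p$-primary torsion. The
transfer of $\partial N/G$ is $\partial N$, which bounds over $\KB$.
Therefore, for some $r$, the disjoint union of $p^r$ copies of $\partial N$
bounds a compact oriented free $G$-manifold over $\KB$. Glue this manifold to
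$p^r$ copies of $N$. The result is a closed oriented $G$-manifold $M_1$ with
an invariant map to $\KB$, whose fixed set consists of $p^r$ copies of $F'$.

Let $M\to\TT^2$ be the pullback of $M_1\to\KB$. Its deck transformation
preserves the orientation, commutes with $G$, and covers the deck
transformation of $\TT^2$. Hence $\theta\sigma(M)=\sigma(M)$. The fixed set of
$M$ consists of $p^r$ copies of a connected double cover $\widehat F$ of $F'$.
By Propositions \ref{prop:residue} and \ref{prop:algebra},
\[
\big(\langle u_1\rangle+\cdots+\langle u_{p^r}\rangle\big)\,w(\widehat F)=0
\]
for some $u_i\in\F_p^\times$. A form of odd rank is a unit of $W(\F_p)$, so
$w(\widehat F)=0$. The maps $\widehat F\to\TT^2$ and $f$ have the same generic
fibers, and Lemma \ref{lm:fiber} applies.
\end{proof}

\begin{remark}
The class $\sigma(M)$ plays the part of $p^r$ times a higher rho invariant of
the end. Its integral form is essential. The class that we detect below has
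order two, so the argument would give nothing if the $L$-groups were replaced
by their images in rational $K$-theory.
\end{remark}

\section{Homology spheres that are not fixed sets}\label{sec:example}

In this section, we construct a homology sphere which violates Theorem
\ref{thm:obstruction}. Homology is taken with coefficients in $\F_p$, where
$p$ is an odd prime. We begin with the fiber.

\begin{lemma}\label{lm:F0}
There is a compact connected oriented polyhedral $\F_p$-homology $4$-manifold
$F_0$, which is a PL manifold away from one point, with the following
properties.
\begin{enumerate}[\rm(1)]
\item $H_1(F_0)=H_3(F_0)=0$, and the intersection form on $H_2(F_0)$ is
nonzero in $W(\F_p)$.
\item There is an orientation-reversing PL homeomorphism $\tau$ of $F_0$ with
$\tau_*^2=-1$ on $H_2(F_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an integer $e$ such that $e^2+1$ is not a square modulo $p$. This is
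possible because the least positive nonresidue is preceded by a residue.
Attach two $2$-handles to the unit ball of $\mathbb C^2$ along the Hopf link
$z_1z_2=0$, with framings $e$ and $-e$. The resulting manifold has
intersection matrix
\[
\begin{pmatrix}e&1\\1&-e\end{pmatrix}.
\]
The determinant $-(e^2+1)$ is prime to $p$, so the boundary is an
$\F_p$-homology $3$-sphere. Attach a cone on the boundary to obtain $F_0$. The
form is anisotropic over $\F_p$, because the negative of its determinant is
not a square. This gives (1).

The map $(z_1,z_2)\mapsto(z_2,\bar z_1)$ reverses the orientation of the ball
and exchanges the two framed circles. It therefore extends over the handles
and the cone. On $H_2(F_0)$, the extension $\tau$ exchanges the two basis
vectors up to sign. The two signs are opposite, since $\tau$ negates
intersection numbers. This gives (2).
\end{proof}

Let $\pi\colon F_1\to\KB$ be the flat bundle with fiber $F_0$ in which $a$
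acts by $\tau$ and $b$ acts trivially. Its total space is an oriented
polyhedral $\F_p$-homology $6$-manifold. The coordinate $s$ defines a map
$s\colon\KB\to S^1=\R/\Z$. We use it to identify the circle
$\alpha=\{t=0\}\subset\KB$ with $S^1$.

\begin{lemma}\label{lm:F1}
The space $F_1$ has the homology of $S^1\times S^5$, and $s\pi$ induces an
isomorphism on $H_1$.
\end{lemma}

\begin{proof}
The map $s\pi$ exhibits $F_1$ as the mapping torus of
$\tau\times(\text{reflection})$ on $F_0\times S^1$. In degrees $0,\dots,5$,
this homeomorphism acts on homology by $1,-1,\tau_*,-\tau_*,-1,1$. Since $p$
is odd and $\tau_*^2=-1$, it has no fixed vector in degrees $1$ through $4$.
Now use the Wang sequence.
\end{proof}

Surgery on a circle would turn $F_1$ into a homology sphere, but it would
destroy the map to $\KB$. We use a variant of surgery after which the map
survives on a double cover.

Let $\gamma\subset F_1$ be a PL section over $\alpha$ which avoids the cone
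points. It has a regular neighborhood $\nu\cong S^1\times D^5$ whose first
coordinate is $s\pi$. Let $Z$ be the boundary of a regular neighborhood of
$\mathbb{RP}^2\vee\mathbb{RP}^2$ in $\R^7$. The neighborhood is acyclic, so
$Z$ is a closed oriented PL manifold with the homology of $S^6$. By general
position,
\[
\pi_1Z=\langle u,v\mid u^2=v^2=1\rangle.
\]
Let $\nu'\cong S^1\times D^5$ be a regular neighborhood of an embedded circle
in $Z$ representing $uv$. Define
\[
F=(F_1-\operatorname{int}\nu)\cup_{S^1\times S^4}(Z-\operatorname{int}\nu'),
\]
where the gluing map is the identity on $S^1$ and is chosen on $S^4$ so that
the orientations match.

\begin{lemma}\label{lm:F}
The oriented polyhedron $F$ is an $\F_p$-homology $6$-sphere. It has a
connected double cover $F'$ with a PL map $f\colon F'\to\KB$ which is
surjective on fundamental groups and has $F_0$ as a generic fiber.
\end{lemma}

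\begin{proof}
The circle $\gamma$ generates $H_1(F_1)$. By Lemma \ref{lm:F1} and duality,
$F_1-\operatorname{int}\nu$ has the homology of a circle, carried by
$S^1\times\{*\}$. By Alexander duality, $Z-\operatorname{int}\nu'$ has the
homology of $S^4$, carried by $\{*\}\times S^4$. The Mayer--Vietoris sequence
shows that $F$ has the homology of $S^6$.

Let $Z'\to Z$ be the double cover with fundamental group
$\langle uv\rangle\cong\Z$. The neighborhood $\nu'$ has two lifts, whose cores
represent $uv$ and $vu=(uv)^{-1}$. So there is a map $Z'\to S^1$ which is the
projection on the first lift and the negative of the projection on the second.
Remove the interiors of the two lifts from $Z'$, and glue in two copies of
$F_1-\operatorname{int}\nu$. This is the double cover $F'$.

We may assume that $\pi(\nu)$ lies in a thin M\"obius band about $\alpha$. Let
$\lambda\colon\KB\to\KB$ be a map, homotopic to the identity and preserving
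$s$, which collapses this band onto $\alpha$ and is the identity outside a
slightly larger band. Define $f$ to be $\lambda\pi$ on the first copy of
$F_1-\operatorname{int}\nu$. On the remaining pieces, let $f$ take values in
$\alpha=S^1$: use the above map on the part of $Z'$, and use $-s\pi$ on the
second copy. These definitions agree on the two boundaries, and all the maps
can be taken PL. The first piece already maps onto $\pi_1\KB$. Over each point
outside the larger band, the fiber of $f$ is $F_0$.
\end{proof}

Lemmas \ref{lm:F0} and \ref{lm:F}, together with Theorem
\ref{thm:obstruction}, give the second main theorem.

\begin{theorem}\label{thm:odd}
For every odd prime $p$, there is an orientable polyhedral $\F_p$-homology
$6$-sphere which is not homeomorphic to the fixed set of any continuous action
of $\Z/p$ on any orientable topological manifold. In particular, it is not the
fixed set of an action of $\Z/p$ on a sphere.\qed
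\end{theorem}

\begin{corollary}\label{cor:quinn}
For every odd prime $p$, there is an orientable, $\F_p$-acyclic, polyhedral
$\F_p$-homology $6$-manifold $X$, properly embedded with even codimension in
some $\R^n$, such that no action of $\Z/p$ on any $\R^{n+j}$ has fixed set
$X\times\{0\}$. Thus \cite[Problem 4.2]{QuinnProblems} has a negative answer,
even for orientable ENRs.
\end{corollary}

\begin{proof}
Let $X$ be the complement of a point in $F$. It is acyclic, and it embeds as a
closed subpolyhedron of $\R^{14}$. An action on a Euclidean space with fixed
set $X$ would extend to the one-point compactification. The fixed set of the
extended action would be homeomorphic to $F$, contrary to Theorem
\ref{thm:odd}.
\end{proof}

\appendix

\section{From infinitesimal control to bounded control}

In this appendix, we construct the metric used in Proposition \ref{prop:Q}.
The notation is that of Section \ref{sec:control}.

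\begin{lemma}\label{lm:metric}
For each controlled set $E\subset T\times T$, there is a proper metric
$\varrho$ on $T$, inducing its topology, such that:
\begin{enumerate}[\rm(1)]
\item $\varrho$ is bounded on $E$, and the simplices have uniformly bounded
diameter;
\item for each $r$, the set $\{\varrho\leq r\}\subset T\times T$ is
controlled;
\item for each $r$ there is an $r'$ such that every ball of radius $r$
contracts in the concentric ball of radius $r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a controlled set $D$ and $L\subset T$, write $D[L]$ for the set of $b$
such that $(a,b)\in D$ for some $a\in L$. If $L$ is compact, then it has
positive distance from $Y$, so $D[L]$ is relatively compact in $T$. It follows
that controlled sets are closed under composition, as well as under finite
unions and transposition.

For each simplex $\Delta$, choose a compact set $L_\Delta\subset T$ containing
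$\Delta\cup D[\Delta]$, inside which $D[\Delta]$ contracts. By Lemma
\ref{lm:box} this is always possible, and $L_\Delta$ can be taken small when
$\Delta$ is near a point of $Y$. Choosing economically, we obtain a controlled
set $D'=\bigcup_\Delta L_\Delta\times L_\Delta$ such that $D[a]$ contracts in
$D'[a]$ for every point $a$.

Now choose symmetric controlled sets $E_1\subset E_2\subset\cdots$, where
$E_1$ contains $E$ and all the sets $\Delta\times\Delta$, and where
\[
E_{i+1}\supset(E_i\circ E_i)\cup E_i'.
\]
Let $\varrho$ be the largest pseudometric which is at most the standard
simplicial path metric, and at most $i$ on $E_i$ for each $i$. It agrees with
the path metric at distances less than one. So it is a metric inducing the
topology, and (1) holds. Two points at distance $\leq r$ are joined by a chain
of at most $r+1$ jumps, each lying in some $E_i$ with $i\leq r+1$, and of
paths of total length at most $r+1$. Since $T$ is finite-dimensional, these
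paths can be replaced by a bounded number of jumps in $E_1$. Hence
$\{\varrho\leq r\}\subset E_i$ for some $i=i(r)$. This gives properness and
(2), and (3) holds with $r'=i+1$.
\end{proof}

\end{document}
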